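\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\title{A Liouville theorem for the critical Neumann problem in nonconvex wedges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the positive solutions to
\[
\begin{cases}
-\Delta u=u^{2^*-1}&\text{in }\Sigma,\\
\quad\frac{\partial u}{\partial\nu}=0&\text{on }\partial\Sigma,
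\end{cases}
\]
where $N\ge3$, $2^*:=\frac{2N}{N-2}$, and $\Sigma\subset\R^N$ is the product of a plane sector of arbitrary opening and an arbitrary convex cone in $\R^{N-2}$. With no assumption at infinity, every solution is a standard bubble centered at a vertex. If the opening exceeds $\pi$, the cone is not convex and the bubble is unstable, and yet no symmetry breaking occurs.

The same proof extends Obata's uniqueness theorem to the spheres with an edge singularity of any cone angle. In particular, their Yamabe constant is not attained for any angle larger than $2\pi$.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be an open cone in $\R^N$, $N\geq3$, and let $2^*:=\frac{2N}{N-2}$. This paper concerns the problem
\begin{equation}\label{eq:1}
\begin{cases}
-\Delta u=u^{2^*-1},\quad u>0&\text{in }\Sigma,\\
\quad\frac{\partial u}{\partial\nu}=0&\text{on }\partial\Sigma.
\end{cases}
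\end{equation}
We call $X_0$ a \textbf{vertex} of $\Sigma$ if $\Sigma+\R X_0=\Sigma$. The origin is always one. For each vertex $X_0$ and each $\eps>0$, the bubble
\begin{equation}\label{eq:bubble}
U_{\eps,X_0}(X):=\left(\frac{\sqrt{N(N-2)}\;\eps}{\eps^2+|X-X_0|^2}\right)^{\frac{N-2}{2}}
\end{equation}
solves \eqref{eq:1}. The basic question is to decide for which cones there are no other solutions.

For $\Sigma=\R^N$ there are none, by the theorems of Obata \cite{o} and of Caffarelli, Gidas and Spruck \cite{cgs}. Lions, Pacella and Tricarico \cite{lpt} proved the same for solutions of finite energy in a convex cone, and Ciraolo, Figalli and Roncoroni \cite{cfr} extended this to anisotropic $p$-Laplacians. Recent work removes the energy assumption in several settings; see \cite{cdgl} for convex cones and \cite{ric,half} for manifolds. All of these results need a convex boundary and nonnegative Ricci curvature.

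The results on nonconvex cones go in the opposite direction. Clapp and Pacella \cite{cp} found the first cones with a nonradial positive solution. Let $\lambda_1(\omega)$ be the first nonzero Neumann eigenvalue of $\omega:=\Sigma\cap\Sp^{N-1}$. Ciraolo, Pacella and Polvara \cite{cpp} showed that the bubble is an unstable critical point of the Sobolev quotient when $\lambda_1(\omega)<N-1$. If, in addition, $\omega$ is smooth and its closure lies in an open hemisphere, they obtained a nonradial solution. Pacella, Polvara and Provenzano \cite{ppp} constructed branches of nonradial solutions that bifurcate at $\lambda_1(\omega)=N-1$. We know of no cone with $\lambda_1(\omega)<N-1$ in which the solutions to \eqref{eq:1} have been classified. This includes the simplest one, the reentrant wedge, which is the blow-up limit of a piecewise smooth domain along a concave edge.

Here we classify the solutions in every wedge, and in a much larger family of cones. Let
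\[
W_\theta:=\{re^{i\vp}:r>0,\ 0<\vp<\theta\}\subset\R^2,\qquad 0<\theta<2\pi,
\]
and let $K$ be any open convex cone in $\R^{N-2}$, possibly the whole space. Our main result states that \emph{every solution to \eqref{eq:1} in $W_\theta\times K$ is a bubble centered at a vertex}; see Theorem \ref{thm:wedge}. Nothing is assumed about the energy, the behavior at infinity or the smoothness of $K$. For $\theta>\pi$ these cones satisfy $\lambda_1(\omega)<N-1$. So convexity is not necessary for the theorem of \cite{lpt} and, among Lipschitz cones, the instability of the bubble does not produce a nonradial solution; see Corollary \ref{cor:radial}.

The proof does not require the sector to fit in the plane. Hence it also applies to the sphere $\Sp^N_\alpha$ with cone angle $\alpha$ along a great $(N-2)$-sphere, the model space for the Yamabe problem on manifolds with edges. Akutagawa and Mondello \cite{am} determined its Yamabe minimizers for $\alpha<2\pi$ and proved that there are none for $\alpha\geq4\pi$. We determine \emph{all conformal metrics of constant scalar curvature, for every $\alpha>0$}, and deduce that there is no minimizer for any $\alpha>2\pi$; see Theorem \ref{thm:sphere}. The two-dimensional counterpart is due to Troyanov \cite{t} and to Prajapat and Tarantello \cite{pt}, and it rests on complex analysis.

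Near a reentrant edge, a solution may a priori contain a term $r^\kappa\cos\kappa\vp$ with $\kappa<1$. Its Hessian is then not square integrable, and Obata's integral identity breaks down. The main task is to show that this term is absent. We first reduce the problem to an equation in a disk, using moving spheres \cite{lz,te} and quotients of solutions to the linearized equation, an idea taken from \cite{bcn,gg}. One such quotient is a planar map $Y$ whose components obey the maximum principle. A singular term would make $Y$ turn around the center of the disk at the rate $1-\kappa$. On the boundary of the disk, however, the equation forces the tangent to the curve $Y$ to turn at a rate of at least $1$. The two facts are incompatible, because oscillations cannot be created between the center and the boundary. This count is in the spirit of Hopf's theorem on spheres of constant mean curvature \cite{h}, of Alessandrini's work on critical points \cite{a} and of Matano's lap number \cite{m}.

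\section{A reduction to two variables}\label{sec:reduction}

For $\alpha>0$ let $M_\alpha$ be the flat cone of total angle $\alpha$, that is, $[0,\infty)\times(\R/\alpha\mathbb Z)$ with the metric $dr^2+r^2d\vp^2$ and with $\{r=0\}$ collapsed to a point. We fix a nonempty open convex cone $K\subset\R^{N-2}$ and, until Theorem \ref{thm:wedge}, we work in
\[
\Sigma:=M_\alpha\times K,\qquad\overline\Sigma:=M_\alpha\times\overline K.
\]
Its points are written $X=(x,z)$, and we set
\[
B_R:=\{X\in\Sigma:|X|<R\},\qquad L:=\{b\in\R^{N-2}:K+\R b=K\}.
\]
The \textbf{edge} is the set $\{x=0\}$, and $\Sigma_0$ is its complement in $\Sigma$. Near each point of $\Sigma_0$, the map $(r,\vp)\mapsto re^{i\vp}$ provides Cartesian coordinates, determined up to a rotation in $x$. Pointwise computations are made in these coordinates.

Rescaling $\vp$ gives a bi-Lipschitz map from $\Sigma$ onto the convex set $\R^2\times K$, which we use to define $H^1$. Equations are understood weakly, with the Neumann condition. Thus, $g$ solves $-\Delta g=f$ if $g\in H^1(B_R)$ for every $R$ and
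\[
\int_\Sigma\nabla g\cdot\nabla\psi=\int_\Sigma f\psi\qquad\text{for all }\psi\in H^1(\Sigma)\text{ with bounded support}.
\]
The bi-Lipschitz map turns $\Delta$ into a uniformly elliptic operator in divergence form on a Lipschitz domain. So the Sobolev inequality, the De Giorgi--Nash--Moser estimates and the Harnack inequality \cite[Chapter 8]{gt} hold up to the boundary, by flattening and reflection.

From now on, $u$ is a solution to \eqref{eq:1} in $\Sigma$. By Trudinger's argument \cite{tr} it is locally bounded. Hence it is continuous and positive in $\overline\Sigma$, and real analytic in $\Sigma_0$. We write
\[
U:=U_{1,0},\qquad V:=(2^*-1)u^{2^*-2},\qquad \Lambda g:=X\cdot\nabla g+\tfrac{N-2}{2}g.
\]
The functions $u^t(X):=e^{(N-2)t/2}u(e^tX)$ also solve \eqref{eq:1}. The quotients $(u^t-u)/t$ solve linear equations with locally bounded potentials, and tend to $\Lambda u$ in $L^2(B_R)$ as $t\to0$. They are therefore bounded in $H^1(B_R)$ and converge uniformly on bounded sets. It follows that $\Lambda u$ is continuous in $\overline\Sigma$ and
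\begin{equation}\label{eq:linearized}
-\Delta(\Lambda u)=V\Lambda u,\qquad \Lambda u(0)=\tfrac{N-2}{2}u(0)>0.
\end{equation}
In the same way, the derivative $\partial_bu$ exists and is continuous in $\overline\Sigma$ for every $b\in L$.

Suppose that $\Lambda u>0$ in $B_R$. Let $F$ be a bounded function or vector field on $B_R\cap\Sigma_0$ with $\nabla F\in L^2$, which vanishes on $\{|X|=R\}$. Testing \eqref{eq:linearized} with $|F|^2/(\Lambda u+\eps)$, extended by zero, and letting $\eps\to0$, we obtain Picone's inequality
\begin{equation}\label{eq:picone}
\int_{B_R}(\Lambda u)^2\Big|\nabla\frac{F}{\Lambda u}\Big|^2\le\int_{B_R}\big(|\nabla F|^2-V|F|^2\big).
\end{equation}

For $\lambda>0$, the Kelvin transform
\[
u_\lambda(X):=(\lambda/|X|)^{N-2}\,u(\lambda^2X/|X|^2)\]
solves \eqref{eq:1} away from the origin.

\begin{lemma}\label{lem:kelvin}
There exists $\lambda>0$ such that $u=u_\lambda$, and $\Lambda u(X)>0$ for all $X\in\overline\Sigma$ with $|X|<\lambda$.
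\end{lemma}

\begin{proof}
Set $A_\lambda:=\{X\in B_\lambda\smallsetminus\{0\}:u>u_\lambda\}$ and $w:=(u-u_\lambda)1_{A_\lambda}$. Then $0\le w\le u$. If $\eta$ is a cut-off function that vanishes near the origin, testing with $\eta^2w$ gives
\[
\int|\nabla(\eta w)|^2\le\int V\eta^2w^2+\int w^2|\nabla\eta|^2.
\]
As $N\ge3$, we may let $\eta\to1$ so that the last integral tends to zero. The Sobolev and H\"older inequalities then yield $\eps_0>0$ such that
\begin{equation}\label{eq:small}
\int_{A_\lambda}u^{2^*}<\eps_0\quad\Longrightarrow\quad A_\lambda=\emptyset.
\end{equation}
Hence $\bar\lambda:=\sup\{\mu:A_\lambda=\emptyset\text{ for all }\lambda\le\mu\}$ is positive. If $0<|X|<\bar\lambda$, the fact that $A_{|X|}=\emptyset$ gives $u^{-t}(X)\le u^t(X)$ for all $t>0$. So $\Lambda u\ge0$ where $|X|<\bar\lambda$, and the inequality is strict by \eqref{eq:linearized} and the Harnack inequality.

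Assume that $\bar\lambda=\infty$. We apply \eqref{eq:picone} to $F=u\zeta^{N/2}$, where $\zeta\ge0$ is Lipschitz and has bounded support. Using the equation for $u$ we get
\[
(2^*-2)\int u^{2^*}\zeta^N\le\frac{N^2}{4}\int u^2\zeta^{N-2}|\nabla\zeta|^2.
\]
By H\"older's inequality, $\int u^{2^*}\zeta^N\le C\int|\nabla\zeta|^N$. Logarithmic cut-off functions now give $u\equiv0$, which is false.

Thus $\bar\lambda<\infty$. If $u\not\equiv u_{\bar\lambda}$, the strong maximum principle gives $u<u_{\bar\lambda}$ in $B_{\bar\lambda}\cap\Sigma_0$. Then $1_{A_\lambda}\to0$ a.e.\ as $\lambda\to\bar\lambda$, and \eqref{eq:small} contradicts the definition of $\bar\lambda$.
\end{proof}

In particular, $\nabla u\in L^2(\Sigma)$ and $u\le C(1+|X|)^{2-N}$. So the restriction of $u$ to $\{0\}\times L$ has a maximum point. We move this point to the origin, apply Lemma \ref{lem:kelvin} again, and rescale. In this way we may, and do, assume that
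\begin{equation}\label{eq:normal}
u=u_1,\qquad \Lambda u>0\ \text{ where }|X|<1,\qquad \partial_bu(0)=0\ \text{ for all }b\in L.
\end{equation}

For a function $g$ we define the vector field
\[
Zg:=\tfrac12(1-|X|^2)\nabla g+(\Lambda g)X,
\]
and we denote its components in $x$ and in $z$ by $Z'g$ and $Z''g$. If $g$ is invariant under the Kelvin transform in the unit sphere, then $\Lambda g$ and $Zg$ vanish on that sphere. A direct computation gives $\Delta Zg=\frac12(1-|X|^2)\nabla\Delta g+(\Delta\Lambda g)X$. Therefore,
\begin{equation}\label{eq:commute}
-\Delta g=u^{2^*-1}\quad\Longrightarrow\quad-\Delta(\Lambda g)=V\Lambda u\quad\text{and}\quad-\Delta(Zg)=V\,Zu.
\end{equation}

\begin{lemma}\label{lem:quotient}
\begin{itemize}
\item[$(i)$] $Z''u/\Lambda u$ is constant in $B_1\cap\Sigma_0$.
\item[$(ii)$] If $K=\R^{N-2}$ and $Z'u$ is bounded in $B_1\cap\Sigma_0$, then $Z'u/\Lambda u$ is parallel there, that is, locally constant in Cartesian coordinates.
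\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The Neumann heat semigroup of any open convex subset of $\R^{N-2}$ satisfies
\[
\|\nabla P_tf\|_\infty\le(2t)^{-1/2}\|f\|_\infty;
\]
see \cite[Section 6]{ags}. The heat semigroup $Q_t$ of $\Sigma$ is the product of those of its two factors, so $\|\nabla_zQ_tf\|_\infty\le(2t)^{-1/2}\|f\|_\infty$. Let $g$ be a bounded solution to $-\Delta g=f$ with $f$ bounded. Then $g=\int_0^\infty e^{-t}Q_t(g+f)\,dt$. Indeed, the difference $d$ of the two sides is a bounded solution to $-\Delta d+d=0$, and testing with truncations of $e^{-|X|}d$ shows that $d=0$. Hence $\nabla_zg$ is bounded. In particular, $F:=Z''u$ is bounded in $B_1$. By \eqref{eq:picone}, it suffices to prove that
\begin{equation}\label{eq:energy}
\int_{B_1}|\nabla F|^2\le\int_{B_1}V|F|^2.
\end{equation}

We approximate $K$ by polyhedral cones. Choose a dense sequence in $K$ and, for large $j$, let $K_j$ be the interior of the convex cone generated by its first $j$ terms. The cones $\Sigma_j:=M_\alpha\times K_j$ increase to $\Sigma$. Hardy's inequality holds in all of them with the same constant, as it is obtained by integration along rays. Since $|X|u^{2^*-1}\in L^2(\Sigma)$, the Neumann problem
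\[
-\Delta u_j=u^{2^*-1}\quad\text{in }\Sigma_j,\qquad \nabla u_j,\ u_j/|X|\in L^2(\Sigma_j),
\]
has a unique solution, and both $L^2$ norms are bounded independently of $j$. Every weak limit of $(u_j)$ solves the same problem in $\Sigma$, so it is equal to $u$. As $u_j-u$ is harmonic, $u_j\to u$ in $C^\infty_{\mathrm{loc}}(\Sigma_0)$.

By uniqueness, $u_j$ is Kelvin invariant. Being locally bounded, it is bounded, and so is $\nabla_zu_j$. Difference quotients show, as before, that $\Lambda u_j$ is a continuous solution to the Neumann problem $-\Delta g=V\Lambda u$ in $\Sigma_j$. Hence $F_j:=Z''u_j$ is bounded in $B_1\cap\Sigma_j$, and it vanishes on the unit sphere.

Outside the edge and the faces of $\Sigma_j$ of codimension at least two, $u_j$ is smooth up to the boundary. On a facet with normal $\nu$ we have $X\cdot\nu=0$ and $\partial_\nu u_j=\partial_\nu\Lambda u_j=0$. So $F_j$ is orthogonal to $\nu$, while $\partial_\nu F_j$ is parallel to $\nu$. Thus $F_j\cdot\partial_\nu F_j=0$. The excluded set has codimension two, so there are logarithmic cut-off functions $\eta$, vanishing near it, with $\eta\to1$ and $\int_{B_1\cap\Sigma_j}|\nabla\eta|^2\to0$. Integrating by parts in $B_1\cap\Sigma_j$ and using \eqref{eq:commute} we get
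\[
\int|\nabla(\eta F_j)|^2=\int\eta^2\,VF\cdot F_j+\int|F_j|^2|\nabla\eta|^2.
\]
Therefore,
\[
\int_{B_1\cap\Sigma_j}|\nabla F_j|^2\le\int_{B_1\cap\Sigma_j}VF\cdot F_j.
\]
Together with Hardy's inequality, this shows that the fields $F_j$, extended by zero, are bounded in $L^2(B_1)$. So they converge weakly to $F$, and Fatou's lemma gives \eqref{eq:energy}.

$(ii)$ Now $\Sigma$ has no boundary, and the same integration by parts applies directly to $F:=Z'u$, with $\eta$ vanishing near the edge. This gives \eqref{eq:energy}, and the claim follows from \eqref{eq:picone}.
\end{proof}

Let $D:=\{x\in M_\alpha:|x|\le1\}$. The next result turns \eqref{eq:1} into an equation on $D$, in which the bubbles correspond to affine functions.

\begin{proposition}\label{prop:reduction}
There is a continuous function $v:D\to(0,\infty)$, real analytic on $D\smallsetminus\{0\}$ up to and including the circle $|x|=1$, such that
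\begin{equation}\label{eq:v}
u(X)=U(X)\;v\Big(\frac{2x}{1+|X|^2}\Big)^{-\frac{N-2}{2}}.
\end{equation}
Set $p:=\nabla v$, $q:=v-x\cdot\nabla v$ and $a^{ij}:=\delta_{ij}-x_ix_j$. Then, on $D\smallsetminus\{0\}$, we have $q>0$ and
\begin{equation}\label{eq:reduced}
v\,a^{ij}v_{ij}=\frac N2\big(1+|p|^2-q^2\big).
\end{equation}
Moreover, if $p$ is bounded, then $p/q$ is parallel.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:quotient}, $Z''u=(\Lambda u)b$ in $B_1$ for some $b\in\R^{N-2}$. We first show that $b=0$. In $B_{1/2}$ we have
\[
\nabla_zu=\sigma\,(b-z),\qquad\text{where }\ \sigma:=\frac{2\Lambda u}{1-|X|^2}
\]
is positive and continuous up to the boundary, and belongs to $H^1$. Fix a smooth function $\chi\ge0$, $\chi\not\equiv0$, with compact support in $\{0<|x|<\frac14\}$, and let $g(z):=\int u(x,z)\chi(x)\,dx$. Then $g$ solves a Neumann problem in $K$ with bounded right-hand side. For $|z|<\frac14$ we have $\nabla g=\bar\sigma(z)(b-z)$, where $\bar\sigma$ is positive, continuous and in $H^1$. So $g$ is in $H^2$ there, and the Neumann condition holds in the sense of traces. As $z\cdot\nu=0$, we get $b\cdot\nu=0$ a.e.\ on $\partial K$ near the origin and hence, by homogeneity, a.e.\ on $\partial K$. This means that $\partial_b1_K=0$, that is, $b\in L$. Now the identity
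\[
\tfrac12(1-|X|^2)\partial_bu+(b\cdot z)\Lambda u=|b|^2\Lambda u
\]
involves only continuous functions. Evaluating it at the origin and using \eqref{eq:normal}, we obtain $b=0$.

Next, we introduce the inverse stereographic projection
\[
\xi:=\frac{2X}{1+|X|^2},\qquad h:=\frac{1-|X|^2}{1+|X|^2}.
\]
The map $X\mapsto\xi$ is a bijection of $B_1$, and we regard $v:=(U/u)^{2/(N-2)}$ as a function of $\xi$. The derivative of $\xi$ along the field $X$ is $h\xi$. For a constant vector $e$, its derivative along $\frac12(1-|X|^2)e+(X\cdot e)X$ is $he$. As $\Lambda U=\frac{N-2}{2}hU$ and $ZU=0$, this gives
\begin{equation}\label{eq:dictionary}
\Lambda u=\frac{N-2}{2}\,\frac{hu}{v}\,(v-\xi\cdot\nabla_\xi v),\qquad Zu=-\frac{N-2}{2}\,\frac{hu}{v}\,\nabla_\xi v.
\end{equation}
Since $Z''u=0$, the function $v$ does not depend on the last $N-2$ components of $\xi$. This proves \eqref{eq:v} in $B_1$ and, by Kelvin invariance and continuity, in $\overline\Sigma$.

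In particular, $u$ depends only on $x$ and $|z|$. Averaging the test functions over the spheres $|z|=\mathrm{const}$, we see that \eqref{eq:v} defines a solution to \eqref{eq:1} in $M_\alpha\times\R^{N-2}$, which satisfies \eqref{eq:normal}. So we may assume that $K=\R^{N-2}$.

On $\{z=0,\ x\ne0\}$ the pair $(h,\vp)$ is an analytic system of coordinates, and $U/u$ is analytic and even in $h$. Hence it is an analytic function of $\vp$ and $h^2=1-|\xi|^2$. This proves that $v$ is analytic up to the circle. By \eqref{eq:normal} and \eqref{eq:dictionary}, $q>0$ for $0<|x|<1$. Hopf's lemma, applied to $\Lambda u$ at the points $(x,0)$ with $|x|=1$, shows that $q>0$ on the circle as well.

By conformal invariance, $\hat u:=u/U$ satisfies, locally on the unit sphere,
\begin{equation}\label{eq:yamabe}
-\Delta_{\Sp^N}\hat u+\tfrac{N(N-2)}{4}\,\hat u=\tfrac{N(N-2)}{4}\,\hat u^{2^*-1}.
\end{equation}
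Equivalently, $v\Delta_{\Sp^N}v=\frac N2(1+|\nabla_{\Sp^N}v|^2-v^2)$. For a function of the first two coordinates,
\[
\Delta_{\Sp^N}v=a^{ij}v_{ij}-N\,x\cdot p,\qquad|\nabla_{\Sp^N}v|^2=|p|^2-(x\cdot p)^2,
\]
and \eqref{eq:reduced} follows. The last statement is a consequence of \eqref{eq:dictionary} and Lemma \ref{lem:quotient}$(ii)$.
\end{proof}

\section{A Liouville theorem for every angle}\label{sec:liouville}

We keep the notation of Proposition \ref{prop:reduction}. Our aim is to show that $p$ is bounded.

We pass to the universal cover $\{(r,\vp):0<r\le1,\ \vp\in\R\}$ of $D\smallsetminus\{0\}$, identify $\R^2$ with $\mathbb C$, and write $x=re^{i\vp}$. Then $v$ and $q$ are $\alpha$-periodic in $\vp$, and $p=e^{i\vp}(v_r+\frac irv_\vp)$. The map
\[
Y:=\frac pq
\]
is real analytic and satisfies
\begin{equation}\label{eq:equivariant}
Y(r,\vp+\alpha)=e^{i\alpha}\,Y(r,\vp).
\end{equation}
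So $Y$ and its derivatives are bounded on each strip $[\delta,1]\times\R$ with $\delta>0$.

\begin{lemma}\label{lem:equation}
The map $Y$ solves $\cL Y=0$, where
\[
\cL=(1-r^2)\partial_r^2+r^{-2}\partial_\vp^2+b_1\partial_r+b_2\partial_\vp.
\]
The coefficients $b_1,b_2$ are real, smooth on $(0,1]\times\R$ and $\alpha$-periodic in $\vp$, and $b_1(1,\vp)=-(N+1)$. If $Y$ is constant on $\{r=1\}$, then it is constant.
\end{lemma}

\begin{proof}
Let $T:=a^{ij}v_{ij}$, and note that $q_k=-x_jv_{jk}$. Differentiating \eqref{eq:reduced} with respect to $x_k$, we find that $y=p_k$ solves
\begin{equation}\label{eq:jacobi}
v\,a^{ij}y_{ij}-\big(2vx+N(p+qx)\big)\cdot\nabla y+Ty=0.
\end{equation}
Since $\nabla q=-x_k\nabla p_k$ and $q_{ij}=-v_{ij}-x_k(p_k)_{ij}$, the left-hand side of \eqref{eq:jacobi} for $y=q$ is $-vT+T\,x\cdot p+Tq=0$. So $q$ also solves \eqref{eq:jacobi}. As $p_j+qx_j=vx_j+a^{ij}v_i$, the quotient satisfies
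\[
a^{ij}Y_{ij}-(N+2)\,x\cdot\nabla Y+a^{ij}g_iY_j=0,\qquad g:=\log(q^2v^{-N}).
\]
In polar coordinates this is $\cL Y=0$, with
\[
b_1=\frac1r-(N+2)r+(1-r^2)g_r,\qquad b_2=\frac{g_\vp}{r^2}.
\]

Suppose that $Y=Y_0$ on $\{r=1\}$ and that $Y\not\equiv Y_0$. By analyticity, $Y=Y_0+(1-r)^kf(\vp)+O((1-r)^{k+1})$ with $k\ge1$ and $f\not\equiv0$. The coefficient of $(1-r)^{k-1}$ in $\cL Y$ is then $k(2k+N-1)f$, a contradiction.
\end{proof}

The next two lemmas describe $Y$ near the center of the disk and on its boundary.

\begin{lemma}\label{lem:center}
If $p$ is unbounded, there exist $\kappa\in(0,1)$ and $c\in\mathbb C\smallsetminus\{0\}$ such that
\[
r^{1-\kappa}\,Y(r,\vp)-c\,e^{i(1-\kappa)\vp}\longrightarrow0\qquad\text{as }r\to0,
\]
together with its derivative in $\vp$, uniformly for $\vp\in\R$.
\end{lemma}

\begin{proof}
Set $r=1/\cosh t$. Equation \eqref{eq:yamabe} for $\hat u=v^{-(N-2)/2}$ becomes
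\[
\hat u_{tt}+\hat u_{\vp\vp}=-\frac{(N-2)\,\hat u_t}{\sinh t\cosh t}+\frac{N(N-2)}{4\cosh^2t}\big(\hat u-\hat u^{2^*-1}\big)
\]
on $(0,\infty)\times(\R/\alpha\mathbb Z)$. The function $\hat u$ lies between two positive constants, so interior estimates bound all of its derivatives for $t\ge1$. Hence the right-hand side and its derivatives are $O(e^{-2t})$.

We expand $\hat u$ in a Fourier series in $\vp$, with frequencies $\kappa\in\frac{2\pi}{\alpha}\{0,1,2,\ldots\}$. Each coefficient is a bounded solution to $f''-\kappa^2f=O(e^{-2t})$. For each of the finitely many $\kappa\le1$, it is therefore a multiple of $e^{-\kappa t}$, up to an error $O(e^{-2t})$. The remaining frequencies are at least some $\kappa_1>1$. The norm $\mu(t)$ in $L^2(\R/\alpha\mathbb Z)$ of the sum of these modes is bounded and satisfies $\mu''\ge\kappa_1^2\mu-Ce^{-2t}$ in the sense of distributions. By comparison, $\mu=O(e^{-t})$. Interior estimates now give
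\[
\hat u=c_0+\sum_{0<\kappa<1}\mathrm{Re}\big(c_\kappa e^{-\kappa t+i\kappa\vp}\big)+O(e^{-t}),\qquad c_0>0,
\]
and this expansion may be differentiated twice.

Note that $e^{-t}=\frac r2(1+O(r^2))$ and $r\partial_r=-\coth t\,\partial_t$. So, if all $c_\kappa$ with $0<\kappa<1$ vanish, then $p$ is bounded. Otherwise, let $\kappa$ be the smallest positive frequency with $c_\kappa\ne0$. Then, for some $a\neq0$,
\[
v=v(0)+\mathrm{Re}\big(a\,r^\kappa e^{i\kappa\vp}\big)+R,\qquad (r\partial_r)^k\partial_\vp^lR=o(r^\kappa)\quad\text{for }k+l\le2.
\]
Hence $r^{1-\kappa}p=\kappa\bar a\,e^{i(1-\kappa)\vp}+o(1)$ and $q=v(0)+o(1)$, where the errors and their derivatives in $\vp$ tend to zero uniformly.
\end{proof}

\begin{lemma}\label{lem:boundary}
If $Y$ is not constant, there are real analytic functions $\rho,\Theta:\R\to\R$, with $\rho\not\equiv0$, and a constant $C$ such that
\[
\partial_\vp Y(1,\vp)=\rho(\vp)\,e^{i\Theta(\vp)}\qquad\text{and}\qquad\Theta(\vp)\ge\vp-C\quad\text{for all }\vp\ge0.
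\]
\end{lemma}

\begin{proof}
In this proof all functions are restricted to $r=1$, and a prime denotes the derivative in $\vp$. Let $\tau:=ix$ be the unit tangent to the circle, and set
\[
m:=\nabla^2v(\tau,\tau),\qquad n:=\nabla^2v(\tau,x).
\]
Then
\[
p=(v-q)x+v'\tau,\qquad p'=nx+m\tau,\qquad q'=-n.
\]
On the circle, \eqref{eq:reduced} reads $vm=\frac N2(1+|p|^2-q^2)$. Differentiating it we get $(vm)'=N(v'm+vn)$, that is,
\begin{equation}\label{eq:ode}
Nn=m'-(N-1)\frac{v'}{v}\,m.
\end{equation}
Moreover, $q^2Y'=qp'+np=n(vx+v'\tau)+qm\tau$. In complex notation,
\begin{equation}\label{eq:tangent}
q^2\,Y'=e^{i\vp}\,(v+iv')\,\zeta,\qquad\text{where }\ \zeta:=n+\frac{iqm}{v+iv'}.
\end{equation}
If $m\equiv0$, then $n\equiv0$ by \eqref{eq:ode}. So $Y'\equiv0$, and $Y$ is constant by Lemma \ref{lem:equation}. Hence $m\not\equiv0$. As
\[
\mathrm{Im}\,\zeta=\frac{qv}{v^2+v'^2}\,m,
\]
the analytic function $\zeta$ is not identically zero. The quotient $\zeta/\bar\zeta$ extends analytically across the zeros of $\zeta$. Writing it as $e^{2i\psi}$, we obtain $\zeta=\rho_0e^{i\psi}$, with $\rho_0$ and $\psi$ real valued and analytic. Note that $\rho_0$ may change sign.

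Suppose that $\psi(\vp_0)\in\pi\mathbb Z$. Then $m(\vp_0)=0$. With $s:=\vp-\vp_0$, we have $m=m_0s^l+O(s^{l+1})$ for some $m_0\ne0$ and $l\ge1$. By \eqref{eq:ode}, $\mathrm{Re}\,\zeta=\frac{l\,m_0}{N}s^{l-1}+O(s^l)$. Therefore,
\[
\tan\psi=\frac Nl\,\frac{qv}{v^2+v'^2}\Big|_{\vp_0}\,s+O(s^2),
\]
and $\psi'(\vp_0)>0$. Thus $\psi$ can cross the multiples of $\pi$ only upwards, so $\psi(\vp)\ge\psi(0)-\pi$ for $\vp\ge0$. By \eqref{eq:tangent}, the claim holds with $\Theta:=\vp+\arctan(v'/v)+\psi$.
\end{proof}

To compare the two descriptions we use the maximum principle, in the following form.

\begin{lemma}\label{lem:path}
Let $S:=[\delta,1]\times\R$ with $\delta\in(0,1)$, and let $y\in C^2(S)$ be a bounded real solution to $\cL y=0$. There is a constant $C$ with the following property. For every $\vp_0\in\R$ and $\eta\in(0,1)$, some path in $S$ joins $(1,\vp_0)$ to the line $\{r=\delta\}$, and along it
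\[
y>y(1,\vp_0)-\eta\qquad\text{and}\qquad|\vp-\vp_0|\le C/\eta.
\]
\end{lemma}

\begin{proof}
We have $\cL(-e^{-\ell r})=\ell e^{-\ell r}\big(b_1-\ell(1-r^2)\big)$. Since $b_1$ is continuous, periodic in $\vp$ and negative at $r=1$, this is bounded above in $S$ by a negative constant if $\ell$ is large. So there is $A>0$, independent of $\vp_0$, such that
\[
\Psi:=A(1-e^{-\ell r})+\sqrt{1+(\vp-\vp_0)^2}
\]
satisfies $\cL\Psi<0$ in $S$. Set
\[
g:=y-\frac{\eta}{A+2}\,\Psi,\qquad t:=y(1,\vp_0)-\eta.
\]
Then $\cL g>0$ and $g(1,\vp_0)>t$. Let $O$ be the component of $\{g>t\}$ in $S$ that contains $(1,\vp_0)$. It is relatively open and path connected. On $O$ we have $y>t$ and, since $y$ is bounded, $|\vp-\vp_0|\le C/\eta$.

The maximum of $g$ over $\overline O$ is larger than $t$. So it is attained at a point of $O$, which is a local maximum of $g$ in $S$. As $\cL g>0$, this point does not satisfy $\delta<r<1$. At a local maximum with $r=1$ we would have $g_r\ge0$, $g_\vp=0$ and $g_{\vp\vp}\le0$, and hence $\cL g=g_{\vp\vp}-(N+1)g_r\le0$. Therefore the point lies on $\{r=\delta\}$.
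\end{proof}

\begin{proposition}\label{prop:bounded}
The gradient $p$ is bounded.
\end{proposition}

\begin{proof}
Assume the contrary. Let $\kappa$ and $c$ be as in Lemma \ref{lem:center}. As $Y$ is not constant, Lemma \ref{lem:boundary} applies. The function $\rho$ has at most countably many zeros, so we may fix $\beta\in\R$ such that $\cos(\Theta-\beta)\ne0$ at all of them. Set
\[
y:=\mathrm{Re}(e^{-i\beta}Y),\qquad f(\vp):=y(1,\vp).
\]
Then $\cL y=0$ and $f'=\rho\cos(\Theta-\beta)$.

We first count the oscillations of $f$. Since $\Theta(\vp)\ge\vp-C$, the analytic function $\cos(\Theta-\beta)$ changes sign at least $T/\pi-C$ times in $(0,T]$, for every $T>0$. By the choice of $\beta$, $f'$ changes sign at each of these points. Let $\vp_1<\vp_2<\cdots$ be all the positive points where $f'$ changes sign. They are alternately local maxima and local minima of $f$, and
\begin{equation}\label{eq:many}
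\vp_k\le\pi k+C\qquad\text{for all }k.
\end{equation}
The amplitudes $d_j:=|f(\vp_{j+1})-f(\vp_j)|$ are positive, and they do not tend to zero. Indeed, fix $\vp_0$ with $f'(\vp_0)\neq0$, and take integers $k_l\to\infty$ with $e^{ik_l\alpha}\to1$. By \eqref{eq:equivariant}, $f'(\vp_0+k_l\alpha)\to f'(\vp_0)$. Since $f''$ is bounded, there exists $d\in(0,1)$ such that
\begin{equation}\label{eq:amplitude}
d_{k-1}\ge d\qquad\text{for infinitely many }k.
\end{equation}

Next, we look at a line $\{r=\delta\}$. By Lemma \ref{lem:center}, there is $\beta'\in\R$ such that
\[
\delta^{1-\kappa}y(\delta,\vp)\longrightarrow|c|\cos\big((1-\kappa)\vp-\beta'\big)\qquad\text{as }\delta\to0,
\]
together with the derivative in $\vp$, uniformly on $\R$. Call $\vp$ a \textbf{crest} if this cosine equals $1$, and a \textbf{trough} if it equals $-1$. Let $H:=1+\sup|f|$. We fix $\delta$ so small that
\begin{itemize}
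\item where $|\cos|\ge\frac12$, the function $y(\delta,\cdot)$ has the sign of the cosine and $|y(\delta,\cdot)|>H$;
\item on each interval where $|\cos|\le\frac12$, it is strictly monotone.
\end{itemize}
Then, for $|t|\le H$, each component of $\{\vp:y(\delta,\vp)>t\}$ contains a crest and no trough. Similarly, each component of $\{\vp:y(\delta,\vp)<t\}$ contains a trough and no crest.

Now take $k\geq3$ as in \eqref{eq:amplitude}, and set
\[
\eta_1:=\tfrac12\min\{d_1,1\},\qquad\eta_j:=\tfrac12\min\{d_{j-1},d_j,1\}\ \ (1<j<k),\qquad\eta_k:=\tfrac d2.
\]
Let $1\le j\le k$. If $\vp_j$ is a local maximum of $f$, we take the path given by Lemma \ref{lem:path} and prolong it along $\{r=\delta\}$. This yields a path $\Gamma_j$ in $S$ from $(1,\vp_j)$ to a point $(\delta,\vp_j^*)$, where $\vp_j^*$ is a crest, with $y>f(\vp_j)-\eta_j$ on $\Gamma_j$. If $\vp_j$ is a local minimum, we do the same with $-y$. Then $\vp_j^*$ is a trough and $y<f(\vp_j)+\eta_j$ on $\Gamma_j$. In both cases,
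\begin{equation}\label{eq:drift}
|\vp_j^*-\vp_j|\le\frac{C}{\eta_j}+\frac{2\pi}{1-\kappa}.
\end{equation}

As $\eta_j+\eta_{j+1}\le d_j$, the paths $\Gamma_j$ and $\Gamma_{j+1}$ are disjoint. Disjoint paths that join the two sides of a strip have their endpoints in the same order on both sides. So $\vp_j^*<\vp_{j+1}^*$. One of these points is a crest and the other is a trough, whence
\[
\vp_{j+1}^*-\vp_j^*\ge\frac{\pi}{1-\kappa}.
\]
We add these inequalities. Since $\eta_1$ and $\eta_k$ do not depend on $k$, it follows from \eqref{eq:many} and \eqref{eq:drift} that
\[
\frac{(k-1)\pi}{1-\kappa}\le\vp_k^*-\vp_1^*\le\pi k+C,
\]
with $C$ independent of $k$. As $\kappa>0$, this is false for large $k$.
\end{proof}

\begin{theorem}\label{thm:cone}
Let $N\ge3$ and $\alpha>0$, and let $K$ be an open convex cone in $\R^{N-2}$. Every solution to \eqref{eq:1} in $M_\alpha\times K$ has the form
\[
u(r,\vp,z)=U_{\eps,(x_0,z_0)}(re^{i\vp},z),
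\]
where $\eps>0$, $z_0$ is a vertex of $K$, and $x_0\in\R^2$. Moreover, $x_0=0$ unless $\alpha$ is an integer multiple of $2\pi$.
\end{theorem}

\begin{proof}
After a translation along $L$ and a rescaling, \eqref{eq:normal} holds. By Propositions \ref{prop:bounded} and \ref{prop:reduction}, $Y$ is constant. As $v=q+x\cdot p=q(1+x\cdot Y)$, we have $1+x\cdot Y>0$ and
\[
\nabla\log v=\frac{Y}{1+x\cdot Y}.
\]
So $v=q_0(1+x\cdot Y)$ for some constant $q_0>0$, and \eqref{eq:reduced} gives $q_0^2(1-|Y|^2)=1$. By \eqref{eq:v}, $u=U_{\eps,(-Y,0)}$ with $\eps=1/q_0$. Finally, \eqref{eq:equivariant} shows that $Y=0$ unless $e^{i\alpha}=1$.
\end{proof}

We now return to cones in $\R^N$. As before, a solution is only required to be in $H^1$ on bounded sets.

\begin{theorem}\label{thm:wedge}
Let $N\ge3$ and $0<\theta<2\pi$, and let $K$ be an open convex cone in $\R^{N-2}$. The solutions to \eqref{eq:1} in $\Sigma=W_\theta\times K$ are exactly the bubbles $U_{\eps,X_0}$, where $\eps>0$ and $X_0$ is a vertex of $\Sigma$.
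\end{theorem}

\begin{proof}
These bubbles are solutions, because $(X-X_0)\cdot\nu=0$ a.e.\ on $\partial\Sigma$. Conversely, the even, $2\theta$-periodic extension in $\vp$ of a solution solves \eqref{eq:1} in $M_{2\theta}\times K$, so Theorem \ref{thm:cone} applies. If $\theta\ne\pi$, then $x_0=0$. If $\theta=\pi$, the evenness in $\vp$ forces $x_0$ to lie on the line $\partial W_\pi$. In both cases $(x_0,z_0)$ is a vertex.
\end{proof}

\begin{corollary}\label{cor:radial}
Let $\pi<\theta<2\pi$, $\Sigma=W_\theta\times K$ and $\omega=\Sigma\cap\Sp^{N-1}$. Then
\begin{itemize}
\item[$(i)$] $\lambda_1(\omega)<N-1$;
\item[$(ii)$] the Sobolev quotient $\int_\Sigma|\nabla u|^2\big/\big(\int_\Sigma|u|^{2^*}\big)^{2/2^*}$ has no minimizer;
\item[$(iii)$] if $K$ contains no line, then $\Sigma$ is a nonconvex Lipschitz cone, contained in a half-space, in which every solution to \eqref{eq:1} is radial.
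\end{itemize}
\end{corollary}

\begin{proof}
$(i)$ Let $\gamma:=\pi/\theta<1$. The function $r^\gamma\cos\gamma\vp$ is harmonic and homogeneous of degree $\gamma$, and it satisfies the Neumann condition. So $\gamma(\gamma+N-2)$ is a Neumann eigenvalue of $\omega$, and it lies in $(0,N-1)$.

$(ii)$ If $u$ were a minimizer, a multiple of $|u|$ would solve \eqref{eq:1}. By Theorem \ref{thm:wedge}, the minimum would be $\big(\int_\Sigma U^{2^*}\big)^{2/N}$. However, as $t\to\infty$, the quotient of $U_{1,(t,0,\ldots,0)}$ in $\Sigma$ tends to $\big(\int_{W_\pi\times K}U^{2^*}\big)^{2/N}$. This is smaller by the factor $\gamma^{2/N}$.

$(iii)$ In this case $K$ lies in a half-space of $\R^{N-2}$, and the origin is the only vertex of $\Sigma$.
\end{proof}

The \textbf{edge-cone sphere} of angle $\alpha$ is
\[
\Sp^N_\alpha:=\{(x,y)\in M_\alpha\times\R^{N-1}:|x|^2+|y|^2=1\},
\]
with the induced metric $g_\alpha$. Away from the edge $\{x=0\}$ it is locally isometric to $\Sp^N$. A conformal metric $\hat u^{4/(N-2)}g_\alpha$ of scalar curvature $N(N-1)$ is given by a positive weak solution $\hat u\in H^1(\Sp^N_\alpha)$ to \eqref{eq:yamabe}. As the conformal Laplacian of $g_\alpha$ is positive, every conformal metric of constant scalar curvature is a multiple of one of these.

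\begin{theorem}\label{thm:sphere}
Let $N\ge3$ and $\alpha>0$, and let $g$ be a conformal metric on $\Sp^N_\alpha$ with scalar curvature $N(N-1)$.
\begin{itemize}
\item[$(i)$] If $\alpha$ is not an integer multiple of $2\pi$, then $g$ is the pull-back of $g_\alpha$ by a conformal transformation that preserves the edge.
\item[$(ii)$] If $\alpha=2\pi k$, then $g$ is the pull-back of a conformal metric of constant curvature $1$ on $\Sp^N$ by the $k$-fold branched covering $\Sp^N_\alpha\to\Sp^N$.
\end{itemize}
Consequently, the Yamabe constant of $\Sp^N_\alpha$ is not attained for any $\alpha>2\pi$.
\end{theorem}

\begin{proof}
The map $X\mapsto(\xi,h)$ sends $M_\alpha\times\R^{N-2}$ conformally onto $\Sp^N_\alpha$ minus one point of the edge, and $u:=U\hat u$ solves \eqref{eq:1}. By Theorem \ref{thm:cone},
\[
g=\Big(\frac{2\eps}{\eps^2+|re^{i\vp}-x_0|^2+|z-z_0|^2}\Big)^2\big(dr^2+r^2d\vp^2+|dz|^2\big).
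\]
This gives $(ii)$. In case $(i)$ we have $x_0=0$, and $g$ is the pull-back of $g_\alpha$ by $(x,z)\mapsto\eps^{-1}(x,z-z_0)$.

In both cases the volume of $g$ is $\frac{\alpha}{2\pi}|\Sp^N|$. So its Yamabe quotient is $(\alpha/2\pi)^{2/N}$ times the Yamabe constant of $\Sp^N$. On the other hand, test functions that concentrate at a regular point show that the Yamabe constant of $\Sp^N_\alpha$ is at most that of $\Sp^N$. Hence there is no minimizer when $\alpha>2\pi$.
\end{proof}

\begin{remark}
Theorem \ref{thm:wedge} cannot be extended in the following two directions. First, the plane sector cannot be replaced by an arbitrary three-dimensional cone, as the examples of \cite{cp,cpp} show already for $N=3$.

Second, the companion theorem of \cite{cgs}, on the radial symmetry of solutions that are singular at the origin, fails in wedges. Indeed, $2^*$ is subcritical in dimension $N-1$, so the quotient
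\[
\frac{\int_\omega\big(|\nabla\psi|^2+\frac{(N-2)^2}{4}\psi^2\big)}{\big(\int_\omega|\psi|^{2^*}\big)^{2/2^*}}
\]
has a positive minimizer $\psi$ in $H^1(\omega)$. A multiple of $|X|^{(2-N)/2}\psi(X/|X|)$ solves \eqref{eq:1} away from the origin. The second variation shows that $\psi$ is not constant if $\lambda_1(\omega)<N-2$. By the proof of Corollary \ref{cor:radial}, this holds whenever $\theta$ is close enough to $2\pi$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{am} K. Akutagawa, I. Mondello, Non-existence of Yamabe minimizers on singular spheres. J. Geom. Anal. 32 (2022).

\bibitem{a} G. Alessandrini, Critical points of solutions of elliptic equations in two variables. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 14 (1987), 229--256.

\bibitem{ags} L. Ambrosio, N. Gigli, G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below. Duke Math. J. 163 (2014), 1405--1490.

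\bibitem{bcn} H. Berestycki, L. Caffarelli, L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 25 (1997), 69--94.

\bibitem{cgs} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth. Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{cdgl} L. Chen, W. Dai, C. Gui, Y. Luo, Liouville theorems for $p$-Laplacian equations in convex cones without finite-energy condition. arXiv:2605.29281.

\bibitem{cfr} G. Ciraolo, A. Figalli, A. Roncoroni, Symmetry results for critical anisotropic $p$-Laplacian equations in convex cones. Geom. Funct. Anal. 30 (2020), 770--803.

\bibitem{cpp} G. Ciraolo, F. Pacella, C. C. Polvara, Symmetry breaking and instability for semilinear elliptic equations in spherical sectors and cones. arXiv:2305.10176.

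\bibitem{cp} M. Clapp, F. Pacella, Existence of nonradial positive and nodal solutions to a critical Neumann problem in a cone. arXiv:1906.09301.

\bibitem{gg} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems. Math. Ann. 311 (1998), 481--491.

\bibitem{gt} D. Gilbarg, N. S. Trudinger, Elliptic partial differential equations of second order. Second edition, Springer, Berlin, 1983.

\bibitem{h} H. Hopf, Differential geometry in the large. Lecture Notes in Math. 1000, Springer, Berlin, 1983.

\bibitem{lz} Y. Y. Li, M. Zhu, Uniqueness theorems through the method of moving spheres. Duke Math. J. 80 (1995), 383--417.

\bibitem{lpt} P.-L. Lions, F. Pacella, M. Tricarico, Best constants in Sobolev inequalities for functions vanishing on some part of the boundary and related questions. Indiana Univ. Math. J. 37 (1988), 301--324.

\bibitem{m} H. Matano, Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation. J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982), 401--441.

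\bibitem{o} M. Obata, The conjectures on conformal transformations of Riemannian manifolds. J. Differential Geom. 6 (1971), 247--258.

\bibitem{ppp} F. Pacella, C. C. Polvara, L. Provenzano, Bifurcation from bubbles in nonconvex cones. arXiv:2512.05766.

\bibitem{pt} J. Prajapat, G. Tarantello, On a class of elliptic problems in $\R^2$: symmetry and uniqueness results. Proc. Roy. Soc. Edinburgh Sect. A 131 (2001), 967--985.

\bibitem{te} S. Terracini, On positive entire solutions to a class of equations with a singular coefficient and critical exponent. Adv. Differential Equations 1 (1996), 241--264.

\bibitem{t} M. Troyanov, Metrics of constant curvature on a sphere with two conical singularities. In: Differential geometry (Pe\~n\'iscola, 1988), Lecture Notes in Math. 1410, Springer, Berlin, 1989, 296--306.

\bibitem{tr} N. S. Trudinger, Remarks concerning the conformal deformation of Riemannian structures on compact manifolds. Ann. Scuola Norm. Sup. Pisa (3) 22 (1968), 265--274.

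\bibitem{ric} Rigidity for the critical $p$-Laplace equation on Riemannian manifolds. Preprint, arXiv:2612.13249.

\bibitem{half} Half-space rigidity for critical semilinear Neumann equations on manifolds with convex boundary. Preprint, arXiv:2612.26594.

\end{thebibliography}

\end{document}
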